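\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\def\DD{\mathbb{D}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
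\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQbar{\overline{\mathbb{Q}}}
\def\Bcal{\mathcal{B}}
\def\Ccal{\mathcal{C}}
\def\Dcal{\mathcal{D}}
\def\Ecal{\mathcal{E}}
\def\Hcal{\mathcal{H}}
\def\Tcal{\mathcal{T}}
\def\Ycal{\mathcal{Y}}
\def\Mscr{\mathscr{M}}
\def\Hbf{\mathbf{H}}
\def\efr{\mathfrak{e}}
\def\gfr{\mathfrak{g}}
\def\mfr{\mathfrak{m}}
\def\nfr{\mathfrak{n}}
\def\sfr{\mathfrak{s}}
\def\ufr{\mathfrak{u}}
\def\vfr{\mathfrak{v}}
\def\glfr{\mathfrak{gl}}
\def\slfr{\mathfrak{sl}}
\def\sofr{\mathfrak{so}}
\def\spfr{\mathfrak{sp}}
\def\Rtilde{\tilde{R}}

\title[Exceptional monodromy of K3 surfaces]{Exceptional monodromy groups of K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic zero, a K3 surface whose transcendental cohomology has no extra endomorphisms has the full special orthogonal group as its monodromy group. We show that this fails in characteristic $p$ and determine all exceptions. There are five, with groups $G_2$, $\Spin_7$, $\PGL_3$, $\PGSp_6$ and $\PGL_4$. For every $p\geq 5$ we prove that each of them occurs and compute its maximal number of moduli.
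\end{abstract}

\maketitle

\section{Introduction}

Many results on the arithmetic of K3 surfaces rest on the fact that their monodromy is as large as possible. Over the complex numbers, Zarhin \cite{Zarhin:Hodge} showed that the endomorphisms of the transcendental Hodge structure form a totally real or CM field, and that the Hodge group is the full special orthogonal or unitary group over this field. Tankeev \cite{Tankeev} and Andr\'e \cite{Andre} proved the corresponding statement for $\ell$-adic monodromy groups in characteristic zero. Zarhin's proof uses that the Hodge cocharacter has a weight space of dimension one. In characteristic $p$, the Newton cocharacter has this property only for ordinary surfaces, whose monodromy was studied by Jiang \cite{Jiang}. For surfaces of larger height, big monodromy appears as a hypothesis, for example in the work of Jiang, Shankar and Yang \cite{JSY} on jumps of the Picard number. To our knowledge, it has been open whether it can fail.

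We show that it can, and we give the complete list of exceptions for surfaces without extra endomorphisms. Let $K$ be a finitely generated field of characteristic $p$, let $X$ be a K3 surface of finite height $h$ over $K$, and let $\ell\neq p$ be a prime. We write $T_\ell(X)$ for the orthogonal complement of $\NS(X_{\bar K})$ in $H^2(X_{\bar K},\QQbar_\ell(1))$. We write $G_\ell(X)\subset\SO(T_\ell(X))$ for the identity component of the Zariski closure of the image of the Galois group. The number of moduli of $X$ is the least transcendence degree over $\FF_p$ of a field of definition of $X_{\bar K}$.

\subsection{The classification}
In characteristic zero, the results above show that $G_\ell(X)=\SO(T_\ell(X))$ whenever $T_\ell(X)$ is irreducible. In characteristic $p$ we have the following.

\begin{theorem}\label{thm classification}
Assume that $G_\ell(X)$ acts irreducibly on $T_\ell(X)$. Then either $G_\ell(X)=\SO(T_\ell(X))$, or $X$ belongs to one of the rows of the following table.
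\begin{equation}\label{eq five}
\begin{array}{l|l|c|c|c}
G_\ell(X) & T_\ell(X) & \textnormal{Picard number} & h & \delta\\ \hline
G_2 & \textnormal{standard, of dimension } 7 & 15 & 2 & 3\\
\Spin_7 & \textnormal{spin, of dimension } 8 & 14 & 2 & 4\\
\PGL_3 & \textnormal{adjoint, of dimension } 8 & 14 & 2 & 1\\
\PGSp_6 & \textnormal{primitive } \wedge^2, \textnormal{ of dimension } 14 & 8 & 3 & 2\\
\PGL_4 & \textnormal{adjoint, of dimension } 15 & 7 & 3 & 1
\end{array}
\end{equation}
\end{theorem}

As in Pink's work on abelian varieties \cite{Pink}, the Newton cocharacter takes the place of the Hodge cocharacter. This alone leaves many candidates. We remove them using the integrality of the break points of Newton polygons and, in one case, companions.

\subsection{Existence and number of moduli}
The second result shows that the list is exact and explains its last column.

\begin{theorem}\label{thm existence}
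Let $p\geq 5$ and fix a row of \eqref{eq five}.
\begin{enumerate}
\item There is a K3 surface over a finitely generated field of characteristic $p$ which belongs to this row and has $\delta$ moduli.
\item No K3 surface in characteristic $p$ which belongs to this row has more than $\delta$ moduli.
\end{enumerate}
\end{theorem}

We have $\delta=\langle 2\rho,\nu\rangle$, where $\nu$ is the dominant Newton cocharacter and $2\rho$ is the sum of the positive roots of the group in the first column. This is the usual formula for the dimension of a central leaf in the sense of Oort \cite{Oort}. So these families behave like central leaves of Shimura subvarieties of the moduli space, although by Zarhin's theorem no such subvarieties exist in characteristic zero.

We construct the families by deforming a surface with many symmetries along the negative slope part of the Lie algebra of the group. The idea that unipotent groups of negative slope describe formal subvarieties of leaves is due to Chai \cite{Chai}, Caraiani and Scholze \cite{CS}, and D'Addezio and van Hoften \cite{DvH}. We work directly in Faltings' deformation rings. The formal families turn out to have the right global monodromy because the five groups are cut out by endomorphisms of the Kuga--Satake variety. The closest earlier result is B\"ultel's construction \cite{Bueltel} of abelian varieties in characteristic $p$ whose monodromy is impossible in characteristic zero. He too imposes tensors through endomorphisms of auxiliary abelian varieties.

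We do not classify the monodromy groups for reducible $T_\ell(X)$, and we make no claim about existence for $p=2,3$.

Section~\ref{sect background} collects the results on crystals that we use. Theorem~\ref{thm classification} is proved in Section~\ref{sect classification}. We construct surfaces with at least $\delta$ moduli in Section~\ref{sect construction} and prove the upper bound in Section~\ref{sect moduli}.

\section{Crystals attached to K3 surfaces}\label{sect background}

\begin{notation}
Let $k=\overline{\FF}_p$, $W=W(k)$ and $L=W[1/p]$. We put $\Rtilde=W[[t_1,\dots,t_r]]$, $R=\Rtilde/p$ and $J=(t_1,\dots,t_r)\subset\Rtilde$. The Frobenius $\sigma$ of $W$ is extended to $\Rtilde$ by $t_i\mapsto t_i^p$. The Frobenius of an isocrystal $E$ over $k$ is denoted by $\Phi$, and so is its $\sigma$-linear extension to $E\otimes\Rtilde[1/p]$. The second cohomology of a K3 surface is always twisted to weight zero. In height $h$ it thus has the slopes $-1/h$ and $1/h$ with multiplicity $h$ each, and the remaining slopes are $0$.
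\end{notation}

\subsection{Crystalline monodromy groups}\label{ss monodromy}
Let $S$ be a smooth geometrically connected variety over a finite field and let $\iota\colon\QQbar_p\to\QQbar_\ell$ be an isomorphism. A lisse $\QQbar_\ell$-sheaf is an $\iota$-companion of an overconvergent $F$-isocrystal with $\QQbar_p$-coefficients if $\iota$ matches their characteristic polynomials of Frobenius at all closed points.

\begin{theorem}[\cite{AE}, \cite{DAddezio}]\label{thm companions}
Let $\Ecal$ be a semisimple overconvergent $F$-isocrystal with $\QQbar_p$-coefficients on $S$.
\begin{enumerate}
\item If $\Ecal$ is irreducible with trivial determinant, it has an irreducible $\iota$-companion.
\item Assume that the characteristic polynomials of $\Ecal$ are rational, and let $\Ecal_\ell$ be a semisimple companion. Then the arithmetic monodromy groups of $\Ecal$ and $\Ecal_\ell$ have the same component group. Their identity components, together with the tautological representations, become isomorphic via $\iota$.
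\end{enumerate}
\end{theorem}

Let $X$ be as in Theorem~\ref{thm classification}. After a finite extension of $K$, it spreads out to a projective family over some $S$ as above. We may assume that all fibres have height $h$, that $\NS(X_{\bar K})$ is generated by line bundles on the family, and that the lisse sheaf $\Tcal_\ell$ with stalk $T_\ell(X)$ has connected monodromy group.

The relative second crystalline cohomology $\Hcal$ is overconvergent \cite{Lazda}. By \cite{Kedlaya}, so is the orthogonal complement $\Tcal\subset\Hcal$ of the Chern classes. We regard both as objects of the $\QQ_p$-linear Tannakian category of overconvergent $F$-isocrystals for the absolute Frobenius. For $s\in S(k)$, let $G_s$ be the Tannaka group of $\Tcal$ for the fibre functor at $s$. It is a subgroup of the orthogonal group of the $L$-vector space $\Tcal_s$.

\begin{proposition}\label{prop crystalline group}
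Over an algebraically closed field containing $L$ and $\QQbar_\ell$, the pairs $(G_s,\Tcal_s)$ and $(G_\ell(X),T_\ell(X))$ are isomorphic. The subspace $\Lie G_s\subset\End(\Tcal_s)$ is stable under $\Phi$. There is a cocharacter $\xi$ of $G_s$ which has weight $j$ on the part of slope $j/h$ of $\Tcal_s$.
\end{proposition}

\begin{proof}
By \cite{KM}, the objects $\Tcal$ and $\Tcal_\ell$ have the same rational characteristic polynomials. Theorem~\ref{thm companions}(2) shows that the semisimplification of $\Tcal\otimes\QQbar_p$ is irreducible. Hence $\Tcal\otimes\QQbar_p$ is irreducible, and the first assertion follows. The Frobenius is a $\sigma$-linear tensor automorphism of the fibre functor, so it normalises $G_s$. The slope decomposition is a tensor grading of this functor, which gives $\xi$.
\end{proof}

\subsection{The Kuga--Satake construction}
Let $p$ be odd and $d$ prime to $p$. We let endomorphisms of an abelian variety act on its first homology $H_1$. This is either the $\ell$-adic Tate module tensored with $\QQbar_\ell$ or, over $k$, the covariant Dieudonn\'e module tensored with $L$. We refer to these as realisations. The Clifford algebra of a quadratic space $V$ is denoted by $\Cl(V)$, and we view $\sofr(V)$ as a Lie subalgebra of it.

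\begin{theorem}[\cite{MP}, \cite{Kisin:points}]\label{thm KS}
There is a smooth $\FF_p$-scheme $\Mscr$ which is an \'etale cover of the moduli stack of primitively polarised K3 surfaces of degree $2d$, and which is \'etale over the special fibre of a $\GSpin$ Shimura variety of hyperspecial level. The latter gives an abelian scheme $A\to\Mscr$ with an action of a ring $C$. For a geometric point $x$, let $V$ be the primitive second cohomology of the K3 surface at $x$ in one of the realisations, with the negative of the intersection form.
\begin{enumerate}
\item We have $\End_C(H_1(A_x))=\Cl(V)$, compatibly with monodromy and Frobenius.
\item The space $N$ of primitive $\QQ$-divisor classes embeds into $\Ccal=\End_C(A_x)\otimes\QQ$, compatibly with the inclusion $V\subset\Cl(V)$ in every realisation.
\item For $x\in\Mscr(k)$ there is an algebraic $\QQ$-subgroup $I\subset\Ccal^\times$ which maps to $\GSpin(V)$ in every realisation. The group $I(\RR)$ is compact modulo scalars. In the $\ell$-adic realisation, $I$ becomes the centraliser in $\GSpin(V)$ of a sufficiently divisible power of Frobenius.
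\end{enumerate}
\end{theorem}

We also use two cases of the Tate conjecture over finitely generated fields of odd characteristic. One is for divisors on K3 surfaces \cite{MP}. The other is for endomorphisms of abelian varieties, together with the semisimplicity of the Tate module \cite{Tate,Zarhin:Tate}.

\subsection{Deformations of the Frobenius}
Let $x\in\Mscr(k)$ and let $\DD$ be the Dieudonn\'e module of $A_x$. The following combines Faltings' description of deformations with Tate tensors \cite[\S 7]{Faltings}, \cite[\S 4]{Moonen} with Kisin's description of the complete local rings of the Shimura variety \cite[\S\S 1.5, 2.3]{Kisin:models}.

\begin{theorem}\label{thm Faltings}
Let $g\in\GL(\DD\otimes\Rtilde)$ be congruent to $1$ modulo $J$, and assume that $g\in\GSpin(V)(\Rtilde[1/p])$. Then there is a morphism $\Spec R\to\Mscr$ through $x$ such that the Dieudonn\'e crystal of $A_R$ has the value $\DD\otimes\Rtilde$ on $\Rtilde$, with constant Hodge filtration and Frobenius $g\Phi$.
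\end{theorem}

We record two standard facts about a crystal whose Frobenius has the form $g\Phi$ with $g\equiv 1\bmod J$. Both follow from the horizontality of Frobenius, because $\sigma^*$ raises the $J$-adic order of differential forms. First, every Frobenius invariant tensor is horizontal. Second, the connection $d+\omega$ satisfies
\begin{equation}\label{eq connection}
\omega\equiv-dg \mod J.
\end{equation}
The next lemma is a form of Dwork's trick. It gives a necessary condition for a tensor to extend from the closed point.

\begin{lemma}\label{lem bounded}
Let $E$ be an isocrystal over $k$ and let $g\in\GL(E\otimes\Rtilde[1/p])$. Assume that $g\equiv1\bmod J$ and that $g-1$ strictly lowers slopes. Let $c\in E\otimes\Rtilde[1/p]$ satisfy $c=g\Phi(c)$, and let $c_0$ be its constant term. Suppose that $gc_0-c_0$ is the sum of an element $y$ of slope $\lambda$ and of terms of smaller slope. Then the power series $\sum_{m\geq0}\Phi^m(y)$ has bounded coefficients.
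\end{lemma}

\begin{proof}
We have $\Phi(c_0)=c_0$, and thus $c-c_0=g\Phi(c-c_0)+(gc_0-c_0)$. Since $\Phi$ is $J$-adically contracting on series without constant term,
\[
c-c_0=\sum_{m\geq0}(g\Phi)^m(gc_0-c_0).
\]
The component of slope $\lambda$ on the right is the series in question. The left hand side has bounded coefficients.
\end{proof}

\section{The classification}\label{sect classification}

We keep the notation of Section~\ref{ss monodromy}. Fix $s\in S(k)$ and put $T=\Tcal_s$ and $\gfr=\Lie G_s$. Then $\dim T\leq21$. As $T$ is orthogonal and absolutely irreducible, $\gfr$ is semisimple. The cocharacter $\xi$ gives gradings
\[
T=T^-\oplus T^0\oplus T^+,\qquad \gfr=\bigoplus_j\gfr_j,
\]
where $T^\pm$ has weight $\pm1$ and dimension $h$. Let $\mfr=[\gfr_0,\gfr_0]$. By highest weight theory, $T^+$ is an absolutely irreducible $\mfr$-module. Types of Lie algebras and representations always refer to an algebraic closure of $L$.

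The Lie algebra $\mfr$ is stable under $\Phi$, and hence so are its invariants in tensor constructions. The Dieudonn\'e--Manin classification gives the following constraint:
\begin{equation}\label{eq divisibility}
\text{if $E$ is a $\Phi$-stable space of tensors of weight $j$, then } h\mid j\dim E.
\end{equation}

\subsection{Simple Lie algebras}

\begin{lemma}\label{lem list}
Let $\gfr\subsetneq\sofr(T)$ be a simple Lie algebra over an algebraically closed field of characteristic zero, acting irreducibly, with $\dim T\leq21$. Let $\xi$ be a non-trivial dominant cocharacter of the corresponding group whose weights on $T$ lie in $\{-1,0,1\}$. Up to a diagram automorphism, we are in one of the following cases. Here $\lambda$ is the highest weight of $T$, written in the basis of simple roots in Bourbaki's numbering.
\[
\begin{array}{c|c|c|c|c|l}
\gfr & \dim T & \lambda & \xi & \dim T^+ & T^+\textnormal{ as a module over }\mfr\\ \hline
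G_2 & 7 & (2,1) & \omega_2^\vee & 2 & \textnormal{standard of }\slfr_2\\
B_3 & 8 & (\frac12,1,\frac32) & \omega_2^\vee & 2 & \textnormal{standard of }\slfr_2\\
A_2 & 8 & (1,1) & \omega_1^\vee & 2 & \textnormal{standard of }\slfr_2\\
C_3 & 14 & (1,2,1) & \omega_3^\vee & 3 & \wedge^2\textnormal{ of }\slfr_3\\
A_3 & 15 & (1,1,1) & \omega_1^\vee & 3 & \textnormal{standard of }\slfr_3\\ \hline
B_3 & 8 & (\frac12,1,\frac32) & 2\omega_1^\vee & 4 & \textnormal{spin of }\sofr_5\\
B_2 & 10 & (1,2) & \omega_1^\vee & 3 & \textnormal{standard of }\sofr_3\\
C_3 & 14 & (1,2,1) & \omega_1^\vee & 4 & \textnormal{standard of }\spfr_4\\
A_3 & 15 & (1,1,1) & \omega_2^\vee & 4 & \textnormal{standard of }\sofr_4\\
B_4 & 16 & (\frac12,1,\frac32,2) & \omega_2^\vee & 4 & \textnormal{spin of }\sofr_5\\
B_4 & 16 & (\frac12,1,\frac32,2) & 2\omega_1^\vee & 8 & \textnormal{spin of }\sofr_7\\
B_3 & 21 & (1,2,2) & \omega_1^\vee & 5 & \textnormal{standard of }\sofr_5\\ \hline
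A_3 & 20 & (1,2,1) & \omega_1^\vee & 6 & \Sym^2\textnormal{ of }\slfr_3\\
C_3 & 21 & (2,2,1) & \omega_3^\vee & 6 & \Sym^2\textnormal{ of }\slfr_3
\end{array}
\]
\end{lemma}

\begin{proof}
The irreducible orthogonal representations of dimension at most $21$ can be read off from Weyl's dimension formula or from \cite{McKayPatera}. Apart from those with image $\sofr(T)$, they are the ones in the table and the following:
\begin{itemize}
\item $A_1$ with $\lambda=(m)$ for $2\leq m\leq10$;
\item $B_2$ with $\lambda=(2,2)$, of dimension $14$;
\item $G_2$ with $\lambda=(3,2)$, of dimension $14$.
\end{itemize}
Now $\xi$ is a combination of fundamental coweights with non-negative integer coefficients, and $\langle\lambda,\xi\rangle=1$. This equation has no solution in the three additional cases. In the others, its solutions are the ones listed. The last two columns are obtained by deleting the node of $\xi$ from the Dynkin diagram.
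\end{proof}

\begin{proposition}\label{prop simple}
Theorem~\ref{thm classification} holds if $\gfr$ is simple.
\end{proposition}

\begin{proof}
We have to exclude the second and third blocks of the table. In the second block, $T^+$ is a self-dual $\mfr$-module. Thus $(T^+\otimes T^+)^{\mfr}$ is a line of weight $2$, and \eqref{eq divisibility} gives $h\mid2$, which is false. In the third block, $(\Sym^3T^+)^{\mfr}$ is the line spanned by the determinant of a symmetric $3\times3$ matrix. Here \eqref{eq divisibility} gives $6\mid3$.
\end{proof}

\subsection{Tensor products}
An irreducible symplectic representation of a simple Lie algebra of dimension at most $10$ is either a standard representation of some $\spfr_{2b}$ or an odd symmetric power for $\slfr_2$. So if a non-trivial rational cocharacter has at most three weights on it, then it is a standard representation of $\spfr_{2b}$ with $b\geq1$.

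\begin{lemma}\label{lem product}
Assume that $\gfr$ is not simple and that $\gfr\neq\sofr(T)$. Then $T$ is the tensor product of the standard representations of $\gfr=\spfr_{2b}\times\slfr_2$ with $b\geq2$, and the factor $\slfr_2$ has weight zero for $\xi$.
\end{lemma}

\begin{proof}
The module $T$ is a tensor product of self-dual representations of the simple factors of $\gfr$. Call a factor active if $\xi$ acts non-trivially on it. Each active factor increases the number of weights of $\xi$ on the tensor product. Hence there are one or two active factors. Let $T'$ be the tensor product of the representations of the other factors, and put $w=\dim T'$.

Suppose first that $T=T_1\otimes T_2\otimes T'$ with two active factors. Then $\xi$ has the weights $\pm\frac12$ on both $T_1$ and $T_2$. We write $\dim T_1=2a$ and $\dim T_2=2b$ with $a\leq b$, so that $h=abw$. If one of $T_1,T_2$ were orthogonal, it would have dimension at least $6$. The remaining tensor factor would then have dimension $2$, and $T$ would be symplectic. So $T_1$ and $T_2$ are the standard representations of $\spfr_{2a}$ and $\spfr_{2b}$. The space $\gfr_1$ is the sum of the symmetric squares of their subspaces of weight $\frac12$. As $ab\leq5$, there are three possibilities.
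\begin{itemize}
\item If $a=b=1$, then $\dim\gfr_1=2$, so $w\mid2$ by \eqref{eq divisibility}. Since $T'$ is orthogonal, we get $w=1$ and $\gfr=\sofr(T)$.
\item If $a=1<b$, then $(\gfr_1)^{\mfr}$ is a line. This forces $h=1$, which is false.
\item If $a=b=2$, then $h=4$ does not divide $\dim\gfr_1=6$.
\end{itemize}

Hence $T=T_1\otimes T'$ with one active factor, and $w\geq2$. The sum $\gfr'$ of the other factors is the largest ideal of $\gfr$ contained in $\gfr_0$. It is therefore a subisocrystal of slope zero. Its $\Phi$-invariants generate a $\QQ_p$-subalgebra $B\subset\End(T)$ which is a form of $\End(T')$.

The algebra $B$ acts on the simple isocrystal $T^+$, so it is a central division algebra of degree $w$. It is also stable under the adjoint involution of $T$, so its Brauer class is killed by $2$. Over $\QQ_p$ this implies $w=2$. Thus $T_1$ is symplectic, and so it is the standard representation of $\spfr_{2b}$. Finally, $b=1$ would give $\gfr=\sofr(T)$.
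\end{proof}

The remaining case requires a global argument.

\begin{proof}[Proof of Theorem~\ref{thm classification}]
By Proposition~\ref{prop simple}, it suffices to exclude the situation of Lemma~\ref{lem product}. There the irreducible constituents of $\wedge^2T$ have the dimensions
\[
3,\qquad b(2b+1),\qquad 3(2b^2-b-1).
\]
Thus $\wedge^2\Tcal\otimes\QQbar_p$ and $\wedge^2\Tcal_\ell$ each have a unique constituent of rank $3$. Call them $\Ecal$ and $\Ecal_\ell$.

Let $\iota\colon\QQbar_p\to\QQbar_\ell$ be any isomorphism. By Theorem~\ref{thm companions}(1) and Chebotarev's theorem, the $\iota$-companions of the constituents of $\wedge^2\Tcal\otimes\QQbar_p$ are the constituents of $\wedge^2\Tcal_\ell$. Hence $\Ecal_\ell$ is the $\iota$-companion of $\Ecal$. Since this holds for all $\iota$, their common characteristic polynomial at a closed point lies in $\QQ[t]$.

Lemma~\ref{lem product} applies at every closed point of $S$ and shows that the roots of this polynomial are $p$-adic units. They are eigenvalues of Frobenius on $\wedge^2H^2(1)$, so they are also units away from $p$ and have all complex absolute values equal to $1$. Therefore they are roots of unity of degree at most $3$. By Chebotarev's theorem, the trace takes only finitely many values on the monodromy group of $\Ecal_\ell$. But this group is $\SO_3$.
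\end{proof}

\section{Construction of the exceptional families}\label{sect construction}

From now on let $p\geq5$. In this section $(G,T,\xi)$ is the split form over $\QQ$ of one of the five triples in the first block of Lemma~\ref{lem list}, and $h=\dim T^+$. For $G_2$ and $\Spin_7$ we take $T$ to be the pure split octonions and all split octonions, respectively. We use the same $\xi$ for both via $G_2\subset\Spin_7$.

In the order of \eqref{eq five}, the pairs $(\dim\gfr_{-1},\dim\gfr_{-2})$ are $(4,1)$, $(6,1)$, $(2,0)$, $(6,0)$ and $(3,0)$. Thus
\begin{equation}\label{eq delta}
\delta=\frac1h\,(\dim\gfr_{-1}+2\dim\gfr_{-2}).
\end{equation}

\subsection{The five representations}

\begin{lemma}\label{lem invariants}
The following hold over an algebraically closed field of characteristic zero.
\begin{enumerate}
\item The group $G$ is the identity component of the pointwise stabiliser of $(\wedge^\bullet T)^G$ in $\SO(T)$.
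\item Every connected reductive subgroup $G'\subset\SO(T)$ with $(\wedge^\bullet T)^{G'}=(\wedge^\bullet T)^G$ acts irreducibly on $T$.
\item In any representation of $G$, a vector of weight zero for $\xi$ which is killed by $\gfr_{-1}$ is fixed by $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $G_2$, $\PGL_3$ and $\PGL_4$ fix a non-zero alternating $3$-form on $T$, and $\Spin_7$ fixes the Cayley $4$-form. For $\PGSp_6$, the invariant forms are the cohomology of the symmetric space $\mathrm{SU}(6)/\mathrm{Sp}(3)$, which has a generator in degree $5$. So the connected stabiliser in (1) is a proper irreducible subgroup of $\SO(T)$. It is simple, because a tensor product of two non-trivial representations of $\gfr$ is reducible. It contains $\xi$ and thus occurs in Lemma~\ref{lem list}. The dimension of $T$ determines the Lie algebra in that list, except for $A_2$ and $B_3$ in dimension $8$. Since $\Spin_7$ contains $-1$, it fixes no non-zero $3$-form. This proves (1).

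For (2), let $E\subsetneq T$ be an irreducible $G'$-submodule. If $E$ is non-degenerate, its volume element is fixed by $G'$ and hence by $G$. Then $E$ is stable under $G$, which is impossible. Otherwise $E$ is isotropic, and there is an isotropic submodule $E'$ dual to it. Consider the element of $\sofr(T)=\wedge^2T$ which acts as $1$ on $E$, as $-1$ on $E'$ and as $0$ on $(E+E')^\perp$. It is fixed by $G'$ and hence by $G$, contradicting Schur's lemma.

For (3), note that $\gfr_{-1}$ generates $\gfr_{<0}$, as $\xi$ is a fundamental coweight. In an irreducible representation, the vectors killed by $\gfr_{<0}$ form the lowest weight space of $\xi$. Since $\gfr$ is simple, this weight is negative unless the representation is trivial.
\end{proof}

Let $U=T^-\oplus T^+$ and let $\tilde\Delta$ be the normaliser of $\xi(\GG_m)$ in $\mathrm{O}(U)$. Its identity component is $\GL(T^+)$, and its other component exchanges $T^+$ and $T^-$. Put $\Delta=\tilde\Delta/\xi(\GG_m)$. This group acts on $\glfr(T^+)$. We call a $\Delta$-torsor over $\RR$ compact if it twists $\glfr(T^+)$ into the Lie algebra of the compact form of $\GL(T^+)$.

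\begin{lemma}\label{lem normaliser}
There is a $\QQ$-subgroup $P\subset\mathrm{O}(T)$ which contains $\xi(\GG_m)$, normalises both $G$ and $\xi(\GG_m)$, and maps isomorphically onto $\tilde\Delta$. In particular, $\Delta$ acts on $T^0$. One can choose $P$ so that the twist of the quadratic space $T^0$ by a compact torsor is definite.
\end{lemma}

\begin{proof}
For $G=\PGL_{h+1}$, let $P$ be generated by the Levi subgroup $\GL_h$ and the automorphism $y\mapsto-y^t$ of $T=\slfr_{h+1}$. Then $T^0=\Lie P$ as a representation of $P$. Its quadratic form is a multiple of $u\mapsto\operatorname{tr}(u^2\mid T)$, which is definite on the compact form.

For $G=G_2$ and $G=\PGSp_6$, let $P$ be the normaliser of $\xi(\GG_m)$ in $G$. Its identity component is $\GL_2$ acting on $T^+$ by the standard representation, or $\GL_3/\mu_2$ acting by $\wedge^2$. In both cases it maps isomorphically onto $\GL(T^+)$. There is a second component because the Weyl group contains $-1$. The representation $T^0$ of $\Delta^\circ=\PGL_h$ is the adjoint one. It is absolutely irreducible, so a non-zero quadratic form invariant under the compact form of $\Delta^\circ$ is definite.

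For $G=\Spin_7$, take the same $P$ as for $G_2$. Then $T^0$ is the quaternion subalgebra of the octonions fixed by $\xi$, and $\Delta$ acts by algebra automorphisms. By the previous case, the norm form of the twisted algebra is definite on the pure quaternions. So the twist is Hamilton's algebra.
\end{proof}

\subsection{Rational tensors at a base point}
We use the following special case of the Honda--Tate theorem for K3 surfaces. It was proved by Taelman \cite{Taelman} assuming semistable reduction, and unconditionally by Ito \cite{Ito}.

\begin{theorem}\label{thm base point}
Let $p\geq5$ and $h\in\{2,3\}$. There is a K3 surface of height $h$ over a finite field of characteristic $p$ whose eigenvalues of Frobenius on $H^2(1)$ are $1$, $\alpha$ and $\alpha^{-1}$. Here $\alpha$ is not a root of unity, and $\alpha$ and $\alpha^{-1}$ have multiplicity $h$ each.
\end{theorem}

To obtain this case, take an imaginary quadratic field in which $p$ splits as $\mathfrak p\bar{\mathfrak p}$, and write $\mathfrak p^m=(\pi)$. Then apply the cited theorem to the polynomial $\bigl((1-t\pi/\bar\pi)(1-t\bar\pi/\pi)\bigr)^h$ with $q=p^{mh}$.

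Let $X_0$ be the base change of this surface to $k$. It has Picard number $22-2h$. The slope zero part of $H^2_{\rm cris}(X_0/W)$ is an orthogonal direct summand on which $\Phi$ is bijective \cite[\S 1.6]{Katz}. The lattice $\NS(X_0)\otimes\ZZ_p$ is saturated in its $\Phi$-invariants \cite{Deligne} and has the same rank. It is therefore unimodular, and $X_0$ has a primitive polarisation of degree prime to $p$.

We fix a corresponding point $x\in\Mscr(k)$ and use the notation $N$, $\Ccal$, $I$ of Theorem~\ref{thm KS}. The quadratic space $N$ is positive definite of dimension $21-2h$.

\begin{proposition}\label{prop rational}
After possibly changing the sign of the quadratic form on $T$, there are a subspace $N''\subset N$ and a $\QQ$-subalgebra $\Bcal\subset\Ccal$ with the following property. For every realisation $V$, with coefficient field $F$, there is an isometry
\[
(N''\perp T)\otimes F\cong V
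\]
under which $\Bcal\otimes F=\Cl(V)^G$. In the crystalline realisation it identifies the part of weight $j$ for $\xi$ with the part of slope $j/h$.
\end{proposition}

\begin{proof}
In each realisation, the orthogonal complement of $N$ in $V$ is a sum of two isotropic subspaces of dimension $h$. They are the eigenspaces of $\alpha^{\pm1}$, or the parts of slope $\pm1/h$. We choose an isometry of this complement with $U\otimes F$ which takes them to $T^\pm\otimes F$. Then
\[
\Ccal\otimes F=\Cl(V)^\xi=\Cl(N)\otimes\Cl(U)^\xi\otimes F.
\]
In the $\ell$-adic case this is Tate's theorem. In the crystalline case the left hand side injects into the right hand side, and the dimensions agree.

Let $\ufr\subset\Lie I$ consist of the elements of trace zero which commute with $N$. In the same way, Theorem~\ref{thm KS}(3) gives $\ufr\otimes F=\glfr(T^+)\otimes F$ in every realisation. Now
\[
\Cl(U)^\xi=\prod_{j=0}^h\End(\wedge^jT^+),
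\]
and $u\in\glfr(T^+)$ acts on $\wedge^jT^+$ by its natural action minus $\frac12\operatorname{tr}(u)$. These modules are simple and pairwise non-isomorphic, so $\glfr(T^+)$ generates this algebra. If $\Dcal\subset\Ccal$ is the subalgebra generated by $\ufr$, it follows that $\Ccal=\Cl(N)\otimes\Dcal$ and that $(\Dcal,\ufr)$ is a $\QQ$-form of $(\Cl(U)^\xi,\glfr(T^+))$.

The automorphism group of the latter pair is $\Delta$. Indeed, the element $1\in\glfr(T^+)$ acts on $\wedge^jT^+$ by $j-h/2$, so an automorphism maps it to itself or to its negative. After composing with an element of $\Delta$, we may assume that it is fixed. The automorphism then preserves the factor $\End(T^+)$ and is inner on it. It therefore agrees with an element of $\PGL(T^+)$ on $\glfr(T^+)$, and hence everywhere.

Thus $(\Dcal,\ufr)$ defines a $\Delta$-torsor $\Ycal$ over $\QQ$. It is compact over $\RR$, since $I(\RR)$ is compact modulo scalars. Let $N'$ be the twist of $T^0$ by $\Ycal$. It is definite by Lemma~\ref{lem normaliser}. Changing the sign of the form on $T$ changes neither the even Clifford algebra of $U$ nor $\Ycal$, so we may assume that $N'$ is positive definite. We have $\dim N'\leq9$ and $\dim N\geq15$. By the Hasse--Minkowski theorem we can write $N=N''\perp N'$.

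Now $\Ccal$ is the twist of $\Cl(N''\perp T)^\xi$ by $\Ycal$. Since $P$ normalises $G$, the subalgebra $\Cl(N''\perp T)^G$ is stable under $\Delta$. We define $\Bcal$ to be its twist. The isometry chosen at the start of the proof gives a point of $\Ycal(F)$, and this point gives an isometry $T^0\otimes F\cong N'\otimes F$. The sum of these two isometries and the identity of $N''$ has the required properties.
\end{proof}

\subsection{Deformation of the base point}
Let $V$ be the crystalline realisation. By Proposition~\ref{prop rational} we view $\gfr\otimes L$ as a subalgebra of $\sofr(V)\subset\End(\DD\otimes L)$, and we denote it again by $\gfr$.

There is a canonical $\mathrm{O}(V)$-equivariant isomorphism $\Cl(V)\cong\wedge^\bullet V$. Lemma~\ref{lem invariants}(1) therefore shows that $\gfr$ is the centraliser of $\Bcal$ in $\sofr(V)$. In particular it is stable under $\Phi$, and $\gfr_j$ has slope $j/h$.

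Put $\efr=\End_W(\DD)$ and $\vfr=\gfr_{<0}\cap\efr$. Choose a $W$-basis $v_1,\dots,v_r$ of $\vfr$ and let
\[
Y=\sum_{i=1}^rt_iv_i,\qquad g=\exp(Y).
\]
The slopes of $\DD$ lie in $[0,1]$, and $Y$ lowers them by at least $1/h$. Hence $Y^{h+1}=0$. As $h<p$, we get $g\in\GL(\DD\otimes\Rtilde)$. Theorem~\ref{thm Faltings} now gives a morphism $\Spec R\to\Mscr$.

Let $K$ be the residue field of $\Mscr$ at the image of the generic point, and let $X$ be the corresponding K3 surface. The field $K$ is finitely generated over $\FF_p$, and $X$ has finite height because it specialises to $X_0$.

\begin{proposition}\label{prop endomorphisms}
Specialisation identifies $\End_C(A_{\bar K})\otimes\QQ$ with $\Bcal$.
\end{proposition}

\begin{proof}
The ring $R$ is strictly henselian, so the $\ell$-adic Tate module of $A_R$ is constant. All geometric endomorphisms of the generic fibre are therefore defined over the fraction field of $R$. They extend to $R$ because $R$ is normal. So it suffices to compute $\End_C(A_R)\otimes\QQ$.

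Let $b\in\Bcal\cap\End(A_x)$. It commutes with $g$. Hence $b\otimes1$ is a Frobenius invariant, and thus horizontal, endomorphism of $\DD\otimes\Rtilde$. The Dieudonn\'e functor over $R$ is fully faithful \cite{deJong}, so $b$ extends to $A_R[p^\infty]$. By the Serre--Tate theorem and Grothendieck's existence theorem it extends to $A_R$.

Conversely, let $c$ be the crystalline realisation of an element of $\End_C(A_R)$, and let $c_0\in\Ccal$ be its specialisation. We apply Lemma~\ref{lem bounded} to $E=\efr\otimes L$, on which $g$ acts by conjugation. Let $v_i'$ be the component of $v_i$ in $\gfr_{-1}$. The lemma shows that
\[
\sum_{m\geq0}\sum_{i=1}^rt_i^{p^m}\,\Phi^m[v_i',c_0]
\]
has bounded coefficients. But $[v_i',c_0]$ has negative slope, so its iterates under $\Phi$ are unbounded unless it vanishes. The $v_i'$ span $\gfr_{-1}$, so $c_0$ commutes with $\gfr_{-1}$. It has weight zero, and Lemma~\ref{lem invariants}(3) gives $c_0\in\Ccal\cap(\Bcal\otimes L)=\Bcal$.
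\end{proof}

\begin{proposition}\label{prop lower bound}
The surface $X$ belongs to the chosen row of \eqref{eq five} and has at least $\delta$ moduli.
\end{proposition}

\begin{proof}
Let $V_\ell$ be the primitive $\ell$-adic cohomology of $X$, identified with that of $X_0$ by specialisation. Let $G'\subset\SO(V_\ell)$ be its connected monodromy group. By the Tate conjecture for $A_K$ and Proposition~\ref{prop endomorphisms}, the group $G'$ is reductive and
\[
(\wedge^\bullet V_\ell)^{G'}=\Bcal\otimes\QQbar_\ell=(\wedge^\bullet V_\ell)^G.
\]
In degree one this gives $V_\ell^{G'}=N''\otimes\QQbar_\ell$. The Tate conjecture for $X$ then shows that $T_\ell(X)=T\otimes\QQbar_\ell$.

By Lemma~\ref{lem invariants}, the group $G'=G_\ell(X)$ is contained in $G$ and acts irreducibly on $T_\ell(X)$. So Theorem~\ref{thm classification} applies, and $X$ belongs to a row of \eqref{eq five} with the same dimension as $T$. The two rows of dimension $8$ are distinguished by the existence of an invariant $3$-form. Hence $G'=G$.

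It remains to count moduli. The lattice $\efr\cap\Phi^{-1}\efr$ consists of the endomorphisms which preserve the Hodge filtration modulo $p$. Thus $\efr/(\efr\cap\Phi^{-1}\efr)$ is the tangent space of the deformation space of $A_x[p^\infty]$. By \eqref{eq connection}, the Kodaira--Spencer map of $A_R$ at the closed point sends $\partial/\partial t_i$ to the class of $-v_i$. Its image is $\vfr/(\vfr\cap\Phi^{-1}\vfr)$.

The length of this module is at least the negative of the sum of the slopes of $\gfr_{<0}$, which is $\delta$ by \eqref{eq delta}. So a smooth formal subscheme of dimension $\delta$ of $\operatorname{Spf}R$ embeds into the completion of $\Mscr_k$ at $x$. It lies in the closure of $\Spec K$, and the claim follows.
\end{proof}

\begin{remark}
By Lemma~\ref{lem list}, none of the five groups has a cocharacter with weights $-1,0,\dots,0,1$. Hence $G_\ell(X)$ does not contain the Hodge group of any lift of $X$ to characteristic zero. Equivalently, for every lift there is a Tate class on a power of $X$ which is not an $\ell$-adic combination of specialisations of Hodge classes.
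\end{remark}

\section{The number of moduli}\label{sect moduli}

We show that the Frobenius of any family with exceptional monodromy locally has the shape used in the previous section.

\subsection{A normal form in constant height}
Consider a K3 surface over $R$ all of whose fibres have the same finite height $h\geq2$. Let $\Hbf$ be the value on $\Rtilde$ of its second crystalline cohomology and let $H=\Hbf/J\Hbf$. By \cite[\S 1.6]{Katz} there is an integral slope decomposition $H=H^-\oplus H^0\oplus H^+$, and $\Phi^{-1}$ preserves $H^-$ and $H^0$. The parts of slope $-1/h$ and $-2/h$ of $\sfr=\sofr(H)$ are
\[
\nfr_1=H^-\otimes H^0,\qquad\nfr_2=\wedge^2H^-.
\]
Thus $\Phi^{-1}$ preserves $\nfr_j$ and is topologically nilpotent on it.

Lift the Hodge line of $\Hbf/p$ to an isotropic line $\Fil^2\subset\Hbf$, with orthogonal complement $\Fil^1$. The lattice
\[
\Hbf'=p^{-1}\Fil^2+\Fil^1+p\Hbf
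\]
does not depend on the lift. By the theorem of Mazur and Ogus \cite[\S 8]{BO}, the Frobenius induces an isomorphism $\sigma^*\Hbf'\to\Hbf$. In particular, $\sfr\cap\Phi^{-1}\sfr$ is the stabiliser of the Hodge line in $H/p$. So the tangent space of the deformation space of the closed fibre is
\[
\Hom(\Fil^2,\Fil^1/\Fil^2)\otimes k=\sfr/(\sfr\cap\Phi^{-1}\sfr).
\]

\begin{definition}
A frame is an isometry $\Hbf\cong H\otimes\Rtilde$, equal to the identity modulo $J$, with the following two properties. The Hodge line of $\Hbf/p$ is constant, and the Frobenius has the form $\exp(Y_1+Y_2)\Phi$ with $Y_j\in\nfr_j\otimes J$.
\end{definition}

\begin{lemma}\label{lem frame}
There exists a frame.
\end{lemma}

\begin{proof}
The Newton--Hodge filtration \cite[Thm.~2.4.2]{Katz} consists of sub-$F$-crystals $\Hbf_1\subset\Hbf_1^\perp\subset\Hbf$. They are direct summands, and $\Hbf_1$ lifts $H^-$.

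We claim that the graded pieces are constant. Up to the Tate twist, $\Hbf_1$ is a Dieudonn\'e crystal. By \cite{deJong} it comes from a Barsotti--Tate group over $R$. This group or its dual is a one-dimensional formal group whose fibres all have height $h$. In the Lubin--Tate space this condition defines the closed point, so $\Hbf_1$ is constant. Its dual $\Hbf/\Hbf_1^\perp$ is then constant too. The middle piece is a unit root crystal, and it is constant because $R$ is strictly henselian.

We trivialise the graded pieces accordingly. Choose a splitting of the filtration which is compatible with the pairing and lifts the slope decomposition of $H$. This gives an isometry $\Hbf\cong H\otimes\Rtilde$.

The Hodge line of $H/p$ is spanned by some $e\in H^+/p$. The image of the Hodge line of $\Hbf/p$ in the top graded piece is the annihilator of the Hodge filtration of $\Hbf_1/p$, and hence is constant. So this line is spanned by an isotropic vector $e+v^0+v^-$, where $v^0\in H^0\otimes JR$ and $v^-\in H^-\otimes JR$.

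Choose $f\in H^-/p$ with $\langle e,f\rangle=1$. Applying $\exp(\pm f\wedge v^0)$, we can achieve $v^0=0$. Then $\langle e,v^-\rangle=0$ by isotropy, and applying $\exp(\pm f\wedge v^-)$ achieves $v^-=0$. We lift these two transformations to $\Rtilde$ and modify the isometry by them.

Now the Hodge line is constant modulo $p$, so the lattice $\Hbf'$ is constant. The Frobenius therefore equals $g\Phi$ with $g\in\mathrm{O}(H\otimes\Rtilde)$. The element $g$ preserves the filtration, is trivial on the graded pieces and is congruent to $1$ modulo $J$. Hence it has the required form.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop tangent bound}
Let $c$ be a finite family of Frobenius invariant tensors of $\Hbf[1/p]$, with value $c_0$ at the closed point. Let $\gfr\subset\sfr\otimes L$ be the annihilator of $c_0$. Then the rank of the Kodaira--Spencer map at the closed point is at most the sum of the absolute values of the negative slopes of $\gfr$.
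\end{proposition}

\begin{proof}
Put $\vfr_j=\nfr_j\cap\gfr$. We first construct a frame with $Y_j\in\vfr_j\otimes J$ for $j=1,2$. Start with any frame, fix $j$, and assume that this already holds for the indices below $j$. Note that $Y_1$ and $Y_2$ commute. Thus
\[
\exp(Y_1+Y_2)c_0-c_0=Y_jc_0+\text{terms of slope less than }-j/h.
\]
Let $\bar\nfr=\nfr_j/\vfr_j$, which is a free $W$-module, and let $y$ be the image of $Y_j$ in $\bar\nfr\otimes J$. The map $v\mapsto vc_0$ is injective on $\bar\nfr\otimes L$ and commutes with $\Phi$. By Lemma~\ref{lem bounded}, the series $z=\sum_{m\geq0}\Phi^m(y)$ has bounded coefficients.

Write $y=\sum y_at^a$ and $z=\sum z_at^a$, with $a$ running over non-zero multi-indices. The equation $z=\Phi(z)+y$ gives $z_{pa}=\Phi(z_a)+y_{pa}$, and hence
\[
z_a=\Phi^{-m}(z_{p^ma})-\sum_{i=1}^m\Phi^{-i}(y_{p^ia}).
\]
The first term tends to zero as $m\to\infty$, because the coefficients of $z$ are bounded. Therefore $z\in\Phi^{-1}\bar\nfr\otimes J$.

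Lift $z$ to $\tilde z\in\Phi^{-1}\nfr_j\otimes J$. The isometry $u=\exp(\tilde z)$ preserves the Hodge line modulo $p$, and both $u$ and $\Phi(u)$ are integral. Changing the frame by $u$ replaces $g=\exp(Y_1+Y_2)$ by $u^{-1}g\Phi(u)$. This leaves $Y_i$ unchanged for $i<j$, and it replaces $Y_j$ by
\[
Y_j-\tilde z+\Phi(\tilde z)\in\vfr_j\otimes J.
\]
After two steps we obtain the desired frame.

Let $\vfr=\vfr_1\oplus\vfr_2$. It satisfies $\Phi^{-1}\vfr\subset\vfr$. By \eqref{eq connection}, the image of the Kodaira--Spencer map is contained in the image of $\vfr$ in $\sfr/(\sfr\cap\Phi^{-1}\sfr)$. This is a quotient of $\vfr/\Phi^{-1}\vfr$, whose length is the negative of the sum of the slopes of $\vfr\otimes L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm existence}]
Let $X$ belong to a row of \eqref{eq five} and have $r$ moduli. Choose a primitive polarisation, and take the closure of the resulting point in an \'etale chart of the moduli stack of polarised K3 surfaces. It has dimension $r$. After passing to a smooth dense open subset and a finite \'etale cover, we obtain a family over a variety $S$ as in Section~\ref{ss monodromy}. It has the same connected monodromy group as $X$, and its Kodaira--Spencer map is injective at every point.

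Let $s\in S(k)$ and let $R$ be the complete local ring of $S_k$ at $s$. The group $G_s$ is reductive. So it is the stabiliser in $\GL(\Hcal_s)$ of the fibres of finitely many morphisms from the unit object to tensor constructions of $\Hcal$. Over $R$ these morphisms give Frobenius invariant tensors of $\Hbf[1/p]$.

Proposition~\ref{prop tangent bound} now applies with $\gfr=\Lie G_s$. By Section~\ref{sect classification}, the cocharacter $\xi$ is the one in the first block of Lemma~\ref{lem list}, and \eqref{eq delta} gives $r\leq\delta$. This proves (2). Together with Proposition~\ref{prop lower bound} it also proves (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} T.~Abe and H.~Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

\bibitem{Andre} Y.~Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. \textbf{305} (1996).

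\bibitem{BO} P.~Berthelot and A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem{Bueltel} O.~B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. \textbf{15} (2005).

\bibitem{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem{Chai} C.-L.~Chai, \emph{Hecke orbits as Shimura varieties in positive characteristic}, Proceedings of the International Congress of Mathematicians (Madrid, 2006), Vol.~II.

\bibitem{DAddezio} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

\bibitem{DvH} M.~D'Addezio and P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem{Deligne} P.~Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

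\bibitem{Faltings} G.~Faltings, \emph{Integral crystalline cohomology over very ramified valuation rings}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem{Ito} K.~Ito, \emph{Unconditional construction of K3 surfaces over finite fields with given $L$-function in large characteristic}, Manuscripta Math. \textbf{159} (2019).

\bibitem{Jiang} R.~Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely intersections, I}, preprint.

\bibitem{JSY} R.~Jiang, A.~N.~Shankar and Z.~Yang, \emph{Picard rank jumps for families of K3 surfaces in positive characteristic}, preprint.

\bibitem{deJong} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).

\bibitem{Katz} N.~M.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem{KM} N.~M.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974).

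\bibitem{Kedlaya} K.~S.~Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{Kisin:models} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{Kisin:points} M.~Kisin, \emph{Mod $p$ points on Shimura varieties of abelian type}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{Lazda} C.~Lazda, \emph{Incarnations of Berthelot's conjecture}, J. Number Theory \textbf{166} (2016).

\bibitem{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015).

\bibitem{McKayPatera} W.~G.~McKay and J.~Patera, \emph{Tables of dimensions, indices, and branching rules for representations of simple Lie algebras}, Marcel Dekker, 1981.

\bibitem{Moonen} B.~Moonen, \emph{Models of Shimura varieties in mixed characteristics}, Galois representations in arithmetic algebraic geometry, Cambridge University Press, 1998.

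\bibitem{Oort} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{Pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998).

\bibitem{Taelman} L.~Taelman, \emph{K3 surfaces over finite fields with given $L$-function}, Algebra Number Theory \textbf{10} (2016).

\bibitem{Tankeev} S.~G.~Tankeev, \emph{Surfaces of type K3 over number fields and the Mumford--Tate conjecture. II}, Izv. Math. \textbf{59} (1995).

\bibitem{Tate} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966).

\bibitem{Zarhin:Tate} Yu.~G.~Zarhin, \emph{Abelian varieties in characteristic $p$}, Math. Notes \textbf{19} (1976).

\bibitem{Zarhin:Hodge} Yu.~G.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983).

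\end{thebibliography}

\end{document}
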